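\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
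\newcommand{\bB}{\mathbf{B}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\tP}{\widetilde{P}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\Lot}{\otimes^{\mathrm{L}}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Sq}{Sq}

\title{Quiver Hecke algebras and link spectra for all simple Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Webster's link homology categorifies the Reshetikhin--Turaev invariants of an arbitrary simple Lie algebra. We refine it to a link invariant with values in module spectra over algebraic $K$-theory, for minuscule and quasi-minuscule colors in every type, and for all colors in simply-laced types after inverting finitely many primes. The construction rests on a second categorification: the Khovanov--Lauda--Rouquier--Webster algebras are Grothendieck groups of categories of coherent sheaves in which the diagram basis is an exceptional collection.
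\end{abstract}

\maketitle

\section{Introduction}

Khovanov homology \cite{Kh} is the cohomology of a spectrum. This theorem of Lipshitz and Sarkar \cite{LS} equips Khovanov homology with Steenrod operations, and it raises the question whether the link homologies of other Lie algebras have spectral refinements too. Krushkal and Wedrich \cite{KW} treated the $\mathfrak{gl}_2$ foam theory as a test case for $\mathfrak{gl}_N$. Their work exhibits the difficulty: the construction uses bases in which composites of structure maps have no cancellations, and such bases are not known in higher rank.

In type $A$ there are the $\mathfrak{sl}_N$ spectra of Jones--Lobb--Sch\"utz for matched diagrams \cite{JLS}, the construction of Hu--Kriz--Somberg at large primes \cite{HKS}, and Kitchloo's filtered equivariant spectra \cite{Ki}. We know of no refinement in any other type. The homology theories themselves were defined for every simple Lie algebra by Webster \cite{W1}, using tensor product versions of the quiver Hecke algebras of Khovanov--Lauda and Rouquier \cite{KL,Ro}. We call all of these \emph{KLRW algebras}. The problem of lifting this higher representation theory to spectra was put forward by Dranowski--Guo--Lauda--Manion \cite{DGLM}.

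In this paper we lift both the algebras and the link homologies. The ground ring is the algebraic $K$-theory spectrum $K(\Bbbk)$, a commutative ring spectrum with $\pi_0=\Z$.

\begin{theorem}\label{thm:links}
Let $\fg$ be a simple Lie algebra. Put $\Bbbk=\Z$ in types $A,D,E$, put $\Bbbk=\F_2$ in types $B,C,F$, and put $\Bbbk=\F_3$ in type $G$. Let $L$ be a framed oriented link whose components are colored by minuscule or quasi-minuscule representations of $\fg$. There is a $q$-graded $K(\Bbbk)$-module spectrum $\X_\fg(L)$ with the following properties.
\begin{enumerate}
\item Its homotopy type, as a module, is an invariant of $L$.
\item For every field $\F$, the bigraded vector space $\pi_*(\X_\fg(L)\otimes_{K(\Bbbk)}\F)$ is Webster's homology of $L$ over $\F$.
\item $\X_\fg(L\sqcup L')\simeq\X_\fg(L)\otimes_{K(\Bbbk)}\X_\fg(L')$.
\end{enumerate}
In types $A,D,E$ the same holds for arbitrary irreducible colors, after inverting an integer $N$ which depends only on the set of colors.
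\end{theorem}

The first statement covers the exterior powers in type $A$, the vector and spin representations of the other classical Lie algebras, and the smallest representation of each exceptional one. The coefficient field $\F$ is unrelated to $\Bbbk$. The ring $K(\Z)$ agrees with the sphere spectrum through degree two. As a result, Webster homology in simply-laced types acquires a Steenrod square $\Sq^2$, which is nonzero in general, and homologically thin $q$-degrees determine ordinary stable homotopy types. There is also a first reduced power at odd primes (Corollary \ref{cor:steenrod}).

The link invariant comes from the following result, which applies for example to every symmetric Kac--Moody type with $\Bbbk=\Z$.

\begin{theorem}\label{thm:klr}
Fix a symmetrizable Cartan matrix and a ring $\Bbbk$ which is admissible for it (Section \ref{sec:kernels}).
\begin{enumerate}
\item The graded KLRW category over $\Z$ is obtained by applying $K_0$ to the morphism categories of a $\Bbbk$-linear $(\infty,2)$-category $\cH$. Its standard basis lifts to full exceptional collections in these categories.
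\item The KLRW category with its concatenation product, and Webster's tensor product algebras, lift to graded $K(\Bbbk)$-linear categories whose morphism spectra are free modules.
\end{enumerate}
\end{theorem}

The proofs use two observations.
\begin{itemize}
\item After a twist by line bundles, convolution in the equivariant $K$-\emph{theory} of quiver flag varieties satisfies the usual graded KLR relations. A dot becomes a tautological line bundle, and the $q$-degree becomes the weight of a central torus. Cancellations are realized by exact triangles, so algebraic $K$-theory supplies all the higher homotopies. The main work is to prove that the resulting spectra are free.
\item The module that Webster assigns to a trivial tangle is rigid in $q$-degree zero, so it has exactly one spectral lift. Invariance then follows without constructing any homotopies by hand.
\end{itemize}

The varieties we use appear in the description of KLR algebras by Borel--Moore homology, due to Varagnolo--Vasserot and Rouquier \cite{VV,Ro}. For a single vertex, the $K$-theoretic operators go back to Demazure and Kostant--Kumar \cite{KoKu}, and the corresponding functors were studied by Arkhipov--Kanstrup \cite{AK} and Hsu \cite{Hs}. Related $2$-categories for tori appear in work of Gammage--Hilburn \cite{GH}. The weight argument in Lemma \ref{lem:weights} is modelled on the theory of grade restriction windows \cite{HL}. A different route to spectral lifts is suggested by the Floer-theoretic description of KLRW algebras in \cite{ADLSZ}.

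We do not construct lifts over the sphere spectrum itself, and we do not treat link cobordisms. These limitations are discussed in Section \ref{sec:relation}.

\section{Webster's model for link homology}\label{sec:webster}

This section fixes conventions and lists the results of \cite{W1} that we use. Let $(a_{ij})_{i,j\in I}$ be a symmetrizable Cartan matrix, with $(\alpha_i,\alpha_j)=d_ia_{ij}$. For each pair with $a_{ij}<0$ choose a direction $i\to j$, write
\[
-a_{ij}=mu,\qquad -a_{ji}=mv,\qquad \gcd(u,v)=1,
\]
and draw $m$ arrows from $i$ to $j$. Thus $d_iu=d_jv$. The letters $m,u,v$ will refer to the pair of vertices under discussion.

\begin{definition}\label{def:klrw}
A \emph{word} is a finite sequence of black letters $i\in I$ and red letters, the latter being dominant weights. A \emph{diagram} $\bi\to\bj$ is a composite of dots on black letters and crossings of adjacent letters. Number the black letters $1,\dots,n$, ignoring the red ones. Diagrams act on $\Z[x_1,\dots,x_n]$ as follows.
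\begin{itemize}
\item A dot on the $r$th black letter $i$ acts by $x_r$. It has degree $2d_i$.
\item The crossing $\tau_r$ of the black letters $r,r+1$, with colors $i,j$ in the source, has degree $-(\alpha_i,\alpha_j)$. It acts by
\[
\tau_rf=\begin{cases}(f-s_rf)/(x_{r+1}-x_r)& i=j,\\ (x_r^v-x_{r+1}^u)^m\,s_rf& i\to j,\\ s_rf&\text{otherwise.}\end{cases}
\]
\item A crossing of the $r$th black letter $i$ with a red letter $\lambda$ has degree $(\lambda,\alpha_i)$. It acts by $x_r^{\langle\alpha_i^\vee,\lambda\rangle}$ if the black letter moves to the right, and by $1$ otherwise.
\item A crossing of two red letters has degree zero and acts by $1$.
\end{itemize}
Let $\sR^\sigma_d(\bi,\bj)$ be the group of operators spanned by diagrams $\bi\to\bj$ of degree $d$ which permute the red letters by $\sigma$. These groups form the \emph{KLRW category} $\sR$. Concatenation of diagrams is denoted by $\boxtimes$.
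\end{definition}

For a word $\bj$, let $C_k$ be the diagram with target $\bj$ that moves the last letter to position $k$ by successive crossings. The \emph{standard diagrams} are defined recursively as
\begin{equation}\label{eq:standard}
C_k\,(A\boxtimes x^a),
\end{equation}
where $A$ is a standard diagram with one letter fewer and $a\geq0$. If the last letter is red, then $a=0$. By the basis theorem \cite{KL,Ro}, \cite[Sections 4 and 6]{W1}, the standard diagrams form a basis of $\sR$. Any other choice of one reduced word for each permutation also gives a basis.

Let $\tT$ be the algebra formed by the part $\sigma=1$ of $\sR$, with idempotents $e(\bi)$ and projective modules $\tP(\bi)=\tT e(\bi)$. Let $\tB$ be the bimodule formed by the part where $\sigma$ is a given simple transposition. Over a field these are Webster's $\tT$ and $\widetilde{\mathfrak B}$, up to a grading shift of the latter, and Definition \ref{def:klrw} is their faithful polynomial representation. A word is \emph{violating} if it begins with a black letter. The \emph{tensor product algebra} $T$ is the quotient of $\tT$ by the idempotents of violating words, and $B=T\otimes_{\tT}\tB\otimes_{\tT}T$. The cyclotomic KLR algebra $R^\lambda_\beta$ is the part of $T$ with one red letter $\lambda$ and black letters of total weight $\beta$.

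All modules are graded, and $q$ denotes the upward shift. Reflecting diagrams in a horizontal line turns a left module $M$ into a right module $\dot M$. We call $M$ \emph{self-dual} if it is isomorphic to the linear dual of $\dot M$. Write $M\circ M'$ for the $\tT$-module induced from $M\boxtimes M'$ along concatenation. By the basis theorem, induction is exact, and up to shifts
\begin{equation}\label{eq:shuffle}
e(\bj)(M\circ M')=\bigoplus e(\bj_1)M\otimes e(\bj_2)M'.
\end{equation}
The sum is over all ways of writing $\bj$ as a shuffle of $\bj_1$ and $\bj_2$ in which the red letters of $\bj_1$ precede those of $\bj_2$. In particular, $M\circ M'$ is a $T$-module if $M$ and $M'$ are.

\subsection{The link homology}
Let $V_\lambda$ be the irreducible $U_q(\fg)$-module with highest weight vector $v_\lambda$. It has a symmetric bilinear form for which $v_\lambda$ has norm one and $E_i$ is adjoint to $F_i$. Let $\langle\,,\rangle$ be this form multiplied by $q^{((\lambda,\lambda)-(\nu,\nu))/2}$ on the weight space $\nu$. The next theorem collects results from \cite[Sections 3--8]{W1}.

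\begin{theorem}[Webster]\label{thm:webster}
Work over a field $\F$. In parts (2)--(5), let $\fg$ be of finite type.
\begin{enumerate}
\item The part of $T$ with a fixed multiset of letters is finite-dimensional.
\item Sending $Te(\lambda i_1\dots i_n)$ to $F_{i_n}\cdots F_{i_1}v_\lambda$ identifies the Grothendieck group of projective modules over $\bigoplus_\beta R^\lambda_\beta$ with the integral form of $V_\lambda$. One has $\dim_q\dot P\otimes_TP'=\langle[P],[P']\rangle$.
\item The part of $T$ with red letters $\lambda,\mu$ and black weight $\alpha$ is standardly stratified. It is filtered by ideals with quotients $\Delta_\beta\otimes_{A_\beta}\dot\Delta_\beta$, where $A_\beta=R^\lambda_{\alpha-\beta}\otimes R^\mu_\beta$, and $\Delta_\beta=R^\lambda_{\alpha-\beta}\circ R^\mu_\beta$ is projective over $A_\beta$.
\item Let $\lambda^*=-w_0\lambda$. Then $R^\lambda_{\lambda+\lambda^*}$ is a matrix algebra. On appending the letter $\lambda^*$, its self-dual simple module becomes a self-dual simple $T$-module $U_\lambda$, supported on words that begin and end with red letters.
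\item The bimodules $B$ are invertible for the derived tensor product. Colored framed tangle diagrams give functors between derived categories of $T$-modules, and isotopic diagrams give isomorphic functors. Up to explicit shifts of the two gradings, a crossing gives $B^{\pm1}\Lot_T-$, a twist of the framing gives the identity, a rightmost cup gives $-\circ U_\lambda$, and a rightmost cap gives the derived tensor product with the reflection of the cup bimodule.
\end{enumerate}
\end{theorem}

Webster's homology of a link is the homology of the complex assigned to a diagram of it. We index it homologically. The shifts in (5) are understood throughout and omitted from the notation.

\begin{definition}\label{def:positive}
A dominant weight $\lambda$ is \emph{$\F$-positive} if the following holds for the cyclotomic algebras of both $\lambda$ and $\lambda^*$ over $\F$: the projective covers of self-dual simple modules satisfy $\langle[P],[P']\rangle\in\delta_{P,P'}+q\Z[q]$.
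\end{definition}

For these projectives $\dot P\otimes_TP'=\Hom(P,P')$. Positivity therefore says that the basic algebras are non-negatively graded, with semisimple part in degree zero.

\begin{example}\label{ex:positive}
A monomial in divided powers applied to $v_\lambda$ is the class of a projective $P$ with $\Hom(P,-)=\dot P\otimes_T-$. So $\lambda$ is positive over every field if $V_\lambda$ and $V_{\lambda^*}$ have bases of such monomials with Gram matrix in $1+q\,\mathrm{Mat}(\Z[q])$. The extremal vectors $v_\nu$ are monomials of norm one, which settles the minuscule case. In the quasi-minuscule representation the only other weight is zero. Its weight space has the basis $F_iv_{\alpha_i}$, with $\alpha_i$ short. Normalizing $d_i=1$ for short roots, the Gram matrix has diagonal entries $1+q^2$ and off-diagonal entries $q$ or $0$. Similarly, all weights of $\mathfrak{sl}_2$ are positive over every field.

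In types $A,D,E$ every $\lambda$ is $\Q$-positive, because the indecomposable projectives give the canonical basis \cite{VV,W2}. The algebra $\bigoplus_\beta R^\lambda_\beta$ has finite rank over $\Z$, by Lemma \ref{lem:quotient} below. Hence its Morita equivalence with the basic algebra is defined over some ring $\Z[1/N]$, and $\lambda$ is $\F_p$-positive for all but finitely many $p$.
\end{example}

\section{Bases for categories of kernels}\label{sec:bases}

In this section we realize diagrams as complexes of coherent sheaves, and show that the standard diagrams form exceptional collections. All fiber products and functors on sheaves are derived.

\subsection{Construction of kernels}\label{sec:kernels}
Call $\Bbbk$ \emph{admissible} if it is $\Z$ or a finite field, and each exponent $u,v$ is either $1$ or a power of the characteristic. The rings in Theorem \ref{thm:links} are admissible. For a vector bundle $W$ on a $\Bbbk$-scheme, let $W^{(u)}$ be its pullback under the $u$th power Frobenius, with $W^{(1)}=W$. This operation is exact, and it takes a line bundle to its $u$th power.

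A \emph{representation} consists of vector bundles $V_i$ and a map $\phi_h\colon V_i^{(u)}\to V_j^{(v)}$ for each arrow $h\colon i\to j$. Let $\fY_\alpha$ be the stack of representations of rank $\alpha$. It is the quotient of a vector space by a product of general linear groups. For a word $\bi$ of black weight $\alpha$, let $\fX_\bi$ be the stack of representations with a flag of subrepresentations $0=V^0\subset\dots\subset V^n=V$, such that $\cL_r=V^r/V^{r-1}$ is a line bundle at the vertex given by the $r$th black letter. Red letters are ignored. The stack $\fX_\bi$ is the quotient of a linear subspace by a Borel subgroup. It is smooth, and it is projective over $\fY_\alpha$.

For a stack $\fY$, let $\Ker(\fY)$ be the $\Bbbk$-linear $(\infty,2)$-category of \emph{kernels}. Its objects are projective morphisms $\fX\to\fY$, its morphism categories are $\QCoh(\fX\times_\fY\fX')$, and composition is convolution. It is a full subcategory of the sheaves of categories on $\fY$; see \cite{BFN,Ga} and also \cite[Section 4]{HM}. We name kernels by the functors they define. Base change and the projection formula hold for kernels. So do the adjunctions $f^*\dashv f_*\dashv f^!$ for a $\PP^1$-bundle or a regular embedding $f$. External product, pullback along a map of bases, and pushforward along a projective map of bases are $2$-functors.

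The stack $\fY_{\alpha,\beta}$ of short exact sequences of representations is smooth over $\fY_\alpha\times\fY_\beta$ and projective over $\fY_{\alpha+\beta}$. Pulling back and pushing forward gives a $2$-functor
\begin{equation}\label{eq:concat}
\boxtimes\colon\Ker(\fY_\alpha)\times\Ker(\fY_\beta)\longrightarrow\Ker(\fY_{\alpha+\beta}),\qquad \fX_\bi\boxtimes\fX_\bj=\fX_{\bi\bj}.
\end{equation}
It is associative up to equivalence, since both triple products are computed by the stack of three-step flags.

\begin{definition}\label{def:kernels}
To a diagram $\bi\to\bj$ we assign a kernel $\fX_\bi\to\fX_\bj$ as follows.
\begin{itemize}
\item The dot $x_r$ is the tensor product with $\cL_r$.
\item If the black letters $r,r+1$ have the same color, forgetting $V^r$ is a $\PP^1$-bundle $\pi$, with relative canonical bundle $\cL_r\otimes\cL_{r+1}^{-1}$. Put $\tau_r=\pi^*\pi_*\,x_{r+1}^{-1}$.
\item If $i\to j$, there is a regular embedding $\iota\colon\fX_{\dots ij\dots}\to\fX_{\dots ji\dots}$. It is the zero locus of the $m$ maps $\cL_{r+1}^u\to\cL_r^v$ induced by the $\phi_h$. The crossing $ij\to ji$ is $x_r^{mv}\iota_*$, and the crossing $ji\to ij$ is $\iota^*$. For distinct colors that are not adjacent we take $m=0$, so that $\iota$ is an isomorphism.
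\item A crossing involving a red letter is the monomial in Definition \ref{def:klrw}.
\end{itemize}
Let $\cH^\sigma_d(\bi,\bj)$ be the stable subcategory of $\QCoh(\fX_\bi\times_{\fY_\alpha}\fX_\bj)$ generated by the diagrams of degree $d$ with red permutation $\sigma$.
\end{definition}

These subcategories are closed under composition and under \eqref{eq:concat}. They form the graded $(\infty,2)$-category $\cH$. Every diagram is the proper pushforward of a line bundle from a quasi-smooth stack, so it is a bounded coherent complex.

The group $\mathbb G_m$ acts on every representation, with weight $d_i$ on $V_i$. Hence each category of kernels is a product of weight subcategories. A check on generators shows that twice the weight of a diagram differs from its degree by a number depending only on its source and target. Thus diagrams of different degrees lie in different factors, and we need not keep track of degrees below.

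\subsection{Relations between kernels}
Let $\cP$ denote the stable subcategory generated by monomials in the dots, with non-negative exponents.

\begin{lemma}\label{lem:relations}
\leavevmode
\begin{enumerate}
\item Distant generators commute. Dots slide through all crossings, except those of two equal black letters. Such a crossing $\tau_r$ commutes with $x_rx_{r+1}$, and there are exact triangles
\begin{equation}\label{eq:nilhecke}
x_r\tau_r\to\tau_rx_{r+1}\to\id,\qquad \tau_rx_r\to x_{r+1}\tau_r\to\id.
\end{equation}
\item Every double crossing lies in $\cP$.
\item The two sides of a braid relation are isomorphic, unless the outer letters are equal and black and the middle letter is different. In that case there is a morphism between them with cone in $\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:concat}, we may assume that no other letters are present. Primes will refer to the target flag.

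(1) The commutation statements follow from \eqref{eq:concat} and the projection formula. The kernel $\tau_r$ is the line bundle $\cL_{r+1}^{-1}$ on a $\PP^1\times\PP^1$-bundle. The diagonal is the zero locus of $\cL'_r\to\cL_{r+1}$, and also of $\cL_r\to\cL'_{r+1}$. The two Koszul resolutions are \eqref{eq:nilhecke}.

(2) For equal black letters the double crossing is zero, because $\pi_*\cL_{r+1}^{-1}=0$. For different black letters, $\iota_*\iota^*$ is the tensor product with a Koszul complex. The homotopy sheaves of the kernel $\iota^*\iota_*$ are the exterior powers of the conormal bundle, placed on the diagonal. After the twist in Definition \ref{def:kernels}, both are built from the monomials that occur in $(x_r^v-x_{r+1}^u)^m$, with the variables exchanged in the second case. A double crossing involving a red letter is a monomial.

(3) Suppose first that a red letter occurs. The only case not covered by the commutation statements in (1) is the word $i\lambda i$. There the two sides are $\tau_1x_1^c$ and $x_2^c\tau_1$, with $c=\langle\alpha_i^\vee,\lambda\rangle$, and we iterate the second triangle in \eqref{eq:nilhecke}.

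Now let all letters be black. If the three colors are distinct, the three crossings involve disjoint sets of coordinates $\phi_h$, and they commute. For the words $iij$ and $jii$, the composite of the two mixed crossings is a pullback or pushforward along the embedding of $\{\phi=0\}$, twisted by a power of $V_j$ or $\det V_i$. It commutes with the remaining crossing by base change.

\emph{The word $iii$.} Let $\ell\subset W\subset V$ and $\ell'\subset W'\subset V$ be the source and target flags. The kernel $\tau_1\tau_2\tau_1$ is the pushforward of
\[
(W/\ell)^{-1}\otimes(V/W)^{-1}\otimes(W'/\ell_1)^{-1}
\]
from the divisor where $\ell_1\to V/W$ vanishes, in the bundle of lines $\ell_1\subset W'$. In the Koszul resolution of $(W'/\ell_1)^{-1}$ on this divisor, one term is acyclic on the fibers. The other is the relative canonical bundle tensored with $(V/W)^{-1}$. So the kernel is the line bundle $(W/\ell)^{-1}\otimes(V/W)^{-2}$ on the space of pairs of flags. The kernel $\tau_2\tau_1\tau_2$ is the pushforward of
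\[
(V/W)^{-1}\otimes(W_1/\ell)^{-1}\otimes(V/W_1)^{-1}\cong(W/\ell)^{-1}\otimes(V/W)^{-2}
\]
from the divisor where $\ell'\to V/W_1$ vanishes, in the bundle of planes $W_1\supset\ell$. The structure sheaf of this divisor pushes forward to $\cO$. Hence the two kernels agree.

\emph{The word $iji$.} Let $\ell,\ell'\subset V_i$ be the source and target lines, with quotients $Q,Q'$. Let $S$ be the smooth stack obtained from the source $\fX_{iji}$ by choosing an arbitrary $\ell'$. Let $D\subset S$ be the divisor $\ell=\ell'$, with equation $\psi$. Then $D=\fX_{iji}$ is the diagonal, and its conormal bundle is $\ell\otimes Q^{-1}$.

Suppose $j\to i$. On $S$ the maps $\phi_h$ take values in $\ell^v$. The stack $\fX_{iji}\times_\fY\fX_{iji}$ is the derived intersection of the $m$ divisors $Z_h=\{\psi^v\phi_h=0\}$. Multiplication by $\psi^v$ gives exact sequences of $\cO_{Z_h}$-modules
\[
0\to\cO_{\{\phi_h=0\}}\otimes\ell'^{\,v}\to\cO_{Z_h}\otimes Q^v\to\cO_{vD}\otimes Q^v\to0 .
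\]
By Definition \ref{def:kernels}, the two sides of the braid relation are the tensor products over $h$ of the first and of the second terms, each twisted by $Q^{-1}$. This gives a morphism between them. Its cone is filtered by the twists by $Q^{-1}$ of tensor products of $t\geq1$ third terms and $m-t$ first terms. Now $\cO_{vD}$ is filtered by the sheaves $\cO_D\otimes(\ell\otimes Q^{-1})^a$ with $0\le a<v$. The homotopy sheaves of $\cO_D^{\otimes t}$ are sums of such sheaves with $0\le a<t$. The $\phi_h$ form a regular sequence on $D$. So the cone is built from the sheaves $\ell^a\otimes Q^{vt-1-a}$ on $D$, with $0\leq a\le vt-1$, tensored with Koszul complexes $V_j^u\to\ell^v$. These lie in $\cP$.

Suppose $i\to j$. Then $\phi_h\colon Q^u\to V_j^v$ and $Z_h=\{\psi^u\phi_h=0\}$. Multiplication by $\phi_h$ gives
\[
0\to\cO_{uD}\otimes Q^u\to\cO_{Z_h}\otimes V_j^v\to\cO_{\{\phi_h=0\}}\otimes V_j^v\to0 .
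\]
The two sides are now the tensor products of the second and of the third terms, twisted by $Q^{-1}$. The same argument applies, with Koszul complexes $Q^u\to V_j^v$. If $i$ and $j$ are not adjacent, both sides equal $Q^{-1}$ on $S$.
\end{proof}

\begin{proposition}\label{prop:generate}
The category $\cH^\sigma_d(\bi,\bj)$ is generated by standard diagrams.
\end{proposition}

\begin{proof}
We induct on the number of crossings. By Lemma \ref{lem:relations}, sliding a dot or applying a braid move changes a diagram by a cone built from diagrams with fewer crossings. So we may move all dots to the source. If the word of crossings is not reduced, braid moves produce a double crossing, and Lemma \ref{lem:relations}(2) lowers the number of crossings. If it is reduced, braid moves turn it into the reduced word used in \eqref{eq:standard}.
\end{proof}

\subsection{Morphisms between standard diagrams}
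Until Theorem \ref{thm:exceptional}, all letters are black. A \emph{Laurent diagram} is a diagram in which negative powers of dots are allowed.

\begin{lemma}\label{lem:adjoints}
Let $\tau_r$ be a crossing and $\bar\tau_r$ the reverse crossing.
\begin{enumerate}
\item Up to a shift, the right adjoint of $\tau_r$ is $\tau_r^R=x_r^e\,\bar\tau_r\,x_{r+1}^\epsilon$. Here $e\in\Z$, and $\epsilon$ is $1$ for equal colors and $0$ otherwise.
\item The left adjoint is a shift of a Laurent diagram. For equal colors it is $x_{r+1}\tau_rx_r[1]$.
\item The cone of the unit $\id\to\tau_r^R\tau_r$ is built from kernels $x_r^e\,A\,x_{r+1}$, where $e\in\Z$ and $A$ is a diagram on the letters $r,r+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For equal colors, $\pi^!=x_rx_{r+1}^{-1}\pi^*[1]$. This gives $\tau_r^R=x_r\tau_rx_{r+1}[1]$ and the stated left adjoint. Since $\pi_*\pi^*=\id$, the unit is the conjugate by $x_{r+1}$ of $\id\to\pi^!\pi_*$. The latter map is obtained from the counit $\pi^*\pi_*\to\id$ by passing to right adjoints. By \eqref{eq:nilhecke} the fiber of that counit is $x_r\tau_r$. So the cone of the unit is $x_{r+1}(x_r\tau_r)^Rx_{r+1}^{-1}=\tau_rx_{r+1}[1]$.

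If $\tau_r=\iota^*$, then $\tau_r^R=\iota_*=x_r^{-mv}\bar\tau_r$. By the Koszul resolution, the cone of the unit is built from positive powers of $x_{r+1}^ux_r^{-v}$.

If $\tau_r=\iota_*x_{r+1}^{mv}$, the normal bundle of $\iota$ is a sum of $m$ copies of $\cL_{r+1}^v\otimes\cL_r^{-u}$, in the numbering of the source. Hence $\tau_r^R=x_r^{-mu}\bar\tau_r[-m]$. The unit is obtained from the counit $\iota^*\iota_*\to\id$ by passing to right adjoints, so its cone is built from positive powers of $x_{r+1}^vx_r^{-u}$. In the last two cases the left adjoints are again twists of shifts of $\bar\tau_r$.
\end{proof}

The next lemma is the only place where we compute sheaf cohomology.

\begin{lemma}\label{lem:weights}
Let $A,A'\colon\bi'\to\bj'$ be Laurent diagrams on $n-1$ letters, and append a letter $i$. Let $c>0$. Then:
\begin{enumerate}
\item $\RHom(A\boxtimes1,A'\boxtimes1)=\RHom(A,A')$;
\item $\RHom(A\boxtimes1,A'\boxtimes x^c)=0$;
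\item $\RHom(x_n\tau_{n-1}(A\boxtimes1),A'\boxtimes x^c)=0$ if $\bj'$ ends in $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\bi=\bi'i$ and $\bj=\bj'i$, of weight $\alpha$. Write $\fY=\fY_\alpha$, $\fY'=\fY_{\alpha-\alpha_i}$ and $\fY^1=\fY_{\alpha-\alpha_i,\alpha_i}$. Points of $\fY^1$ are extensions $0\to H\to V\to\cL\to0$, where $\cL=\cL_n$. Consider the maps
\[
\fX_{\bi'}\times_{\fY'}\fX_{\bj'}\xleftarrow{\ \gamma\ }\fX_\bi\times_{\fY^1}\fX_\bj\xrightarrow{\ \delta\ }\fX_\bi\times_\fY\fX_\bj .
\]
By definition $A\boxtimes x^c=\delta_*(\gamma^*A\otimes\cL^c)$.

The map $\gamma$ is a base change of $\fY^1\to\fY'$. The latter is the quotient of the vector bundle $E=\bigoplus_{h\colon i\to j}\Hom(\cL^u,H_j^{(v)})$ by the group $G\rtimes\mathbb G_m$, where $G=\Hom(\cL,H_i)$ and $\mathbb G_m$ scales $\cL$. So $\gamma_*$ is computed by the weight zero part of a cosimplicial object formed from the functions on $E\times G^{\bullet}$. These functions have non-negative weights, and only the constants have weight zero. Therefore
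\begin{equation}\label{eq:push}
\gamma_*\gamma^*A'=A',\qquad\gamma_*(\gamma^*A'\otimes\cL^c)=0\quad\text{for }c>0.
\end{equation}

Let $M$ be the kernel $\id$ or $x_n\tau_{n-1}$ on the word $\bj$. Adjunction and base change give, for every $c\geq 0$,
\begin{equation}\label{eq:restrict}
\RHom(M(A\boxtimes1),A'\boxtimes x^c)=\RHom(\delta^*M*\gamma^*A,\ \gamma^*A'\otimes\cL^c),
\end{equation}
where $*$ is convolution over $\fY^1$. We now describe $\delta^*M$.

The kernel $M$ is a line bundle on a correspondence $S$, which is either $\fX_\bj$ or a $\PP^1$-bundle over it. This line bundle is trivial on the diagonal $\fX_\bj\subset S$. Thus $\delta^*M$ is the pushforward of a line bundle from
\[
S'=S\times_{\fY^1\times_\fY\fY^1}\fY^1 .
\]
The classical truncation of $S'$ is the diagonal $\fX_\bj$. Let $\mathcal N$ be the conormal complex of $\fX_\bj$ in $S'$. It is an extension of $\mathbb L_{\fY^1/\fY}[1]$ by the conormal bundle of $\fX_\bj$ in $S$. The stack $\fY^1$ is the zero locus of the maps $V_j^{(u)}\to\cL^v$, for the arrows $j\to i$, in the bundle of quotient lines of $V_i$ over $\fY$. Hence $\mathcal N$ has a finite filtration with quotients among
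\[
\cL_{n-1}\otimes\cL^{-1},\qquad H_i\otimes\cL^{-1}[1],\qquad H_j^{(u)}\otimes\cL^{-v}[2].
\]
Each of these is the product of a negative power of $\cL$ and a perfect complex pulled back from $\fX_{\bj'}$. It follows that for $a\geq1$ the derived symmetric power $\mathrm{LSym}^a\mathcal N$ has a finite filtration with quotients of the same form.

The derived adic filtration of $\cO_{S'}$ along $\fX_\bj$ has quotients $\mathrm{LSym}^a\mathcal N$. Its $a$th step is $a$-connective, by Quillen's convergence theorem \cite[Section 4]{Bh}. We obtain a decreasing filtration of $\delta^*M*\gamma^*A$ whose steps become arbitrarily highly connected. Its first quotient is $\gamma^*A$. The other quotients are built from objects $\gamma^*A''\otimes\cL^{-c'}$ with $c'>0$, and by \eqref{eq:push} these contribute nothing to \eqref{eq:restrict}. The target in \eqref{eq:restrict} is bounded, so the filtration converges. Hence \eqref{eq:restrict} equals $\RHom(\gamma^*A,\gamma^*A'\otimes\cL^c)$, and all three claims follow from \eqref{eq:push}.
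\end{proof}

\begin{proposition}\label{prop:semiorth}
Let $\bi=\bi'i$ and $\bj$ have length $n$, and let $k,l$ be positions of the letter $i$ in $\bj$. For Laurent diagrams $A,A'$ with source $\bi'$ and suitable targets,
\[
\RHom\bigl(C_k(A\boxtimes x^a),\,C_l(A'\boxtimes x^b)\bigr)=
\begin{cases}0& a<b,\\ 0& a=b,\ k<l,\\ \RHom(A,A')&a=b,\ k=l.\end{cases}
\]
\end{proposition}

\begin{proof}
Call a kernel $M$ between words ending in $i$ \emph{negligible} if
\[
\RHom(A_1\boxtimes1,M(A_2\boxtimes1))=0
\]
for all Laurent diagrams $A_1,A_2$. Negligible kernels are closed under shifts and cones. They are also closed under composition on either side with Laurent diagrams on the first $n-1$ letters, since the left adjoints of these are shifts of Laurent diagrams.

For $c>0$, the kernel $x_n^c$ is negligible by Lemma \ref{lem:weights}(2). So is $\tau_{n-1}x_n^c$ for equal colors, by Lemma \ref{lem:weights}(3) and the formula for the left adjoint. A standard diagram between words ending in $i$ is obtained from $x_n^{a}$ or $\tau_{n-1}x_n^{a}$ by composing with diagrams on the first $n-1$ letters. Proposition \ref{prop:generate} therefore gives:
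\begin{equation}\label{eq:negligible}
Mx_n\text{ is negligible for every diagram }M.
\end{equation}

Let $z_l$ be the product of the dots on all letters $i$ in positions $\geq l$. By Lemma \ref{lem:relations}(1) it commutes with $C_l=\tau_l\cdots\tau_{n-1}$, and in the source of $C_l$ it is divisible by $x_n$. Next apply Lemma \ref{lem:adjoints}(1) to $C_k^R=\tau_{n-1}^R\cdots\tau_k^R$. Each factor $x_r^e$ commutes with everything to its left, and each factor $x_{r+1}^\epsilon$ with everything to its right. Up to a shift we get
\[
C_k^R=y\,\bar C_k\,z_{k+1},
\]
where $\bar C_k$ is the reverse diagram and $y$ is a Laurent monomial in $x_1,\dots,x_{n-1}$.

The complex in the statement is $\RHom(A\boxtimes1,\,C_k^RC_lx_n^{b-a}(A'\boxtimes1))$. If $a<b$, it vanishes by \eqref{eq:negligible}. If $a=b$ and $k<l$, then $z_l$ divides $z_{k+1}$. Moving $z_l$ through $C_l$ produces a factor $x_n$, and \eqref{eq:negligible} applies again.

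In the last case it suffices, by Lemma \ref{lem:weights}(1), to show that the unit $\id\to C_k^RC_k$ has negligible cone. This is clear for $k=n$. For $k<n$ write $C_k=\tau_kC$, where $C$ moves the last letter to position $k+1$. The unit factors through $C^RC$, so by descending induction we need only consider the cone of $C^RC\to C^R\tau_k^R\tau_kC$. By Lemma \ref{lem:adjoints}(3) it is built from kernels
\[
C^R\,x_k^e\,A''\,x_{k+1}\,C=y\,x_k^e\,\bar C\,A''\,z_{k+1}\,C,
\]
where $A''$ is a diagram on the letters $k,k+1$, and $y$ and $z_{k+1}$ now refer to $C$. Moving $z_{k+1}$ through $C$ shows that these kernels are negligible.
\end{proof}

\begin{theorem}\label{thm:exceptional}
The standard diagrams in $\cH^\sigma_d(\bi,\bj)$ form a finite full exceptional collection. That is, they generate, each has $\RHom(A,A)=\Bbbk$, and they can be totally ordered so that $\RHom(A,A')=0$ for $A<A'$.
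\end{theorem}

\begin{proof}
They generate by Proposition \ref{prop:generate}, and there are finitely many in each degree. For the rest we treat all degrees together and induct on the number of letters. The empty word has endomorphism category $\QCoh(\operatorname{Spec}\Bbbk)$.

If the last letter of $\bi$ is red, the position $k$ in \eqref{eq:standard} is determined by $\sigma$. The kernel $C_k$ is then a line bundle, and the claim follows by induction. If the last letter is black, it passes red letters in $C_k$ only by moving left, which contributes the identity kernel. So Proposition \ref{prop:semiorth} applies to the underlying black words. Order the diagrams \eqref{eq:standard} first by $a$, then by $k$, and then by the order on $A$ given by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:klr}(1)]
The line bundles $\cL_r^{\pm1}$ generate a Laurent polynomial ring in $K_0(\fX_\bi)$; they are independent because they are so on the split representation with $\phi=0$. On this ring $\pi^*\pi_*$ acts by
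\[
f\longmapsto\frac{x_{r+1}f-x_r\,s_rf}{x_{r+1}-x_r}.
\]
The functor $\iota^*$ acts by $s_r$, and $\iota_*$ acts by $(1-x_{r+1}^ux_r^{-v})^ms_r$. So the kernels of Definition \ref{def:kernels} induce the operators of Definition \ref{def:klrw}. This gives a map $K_0(\cH)\to\sR$ compatible with composition and concatenation. By Theorem \ref{thm:exceptional} it takes a basis to a basis.
\end{proof}

\section{The link spectrum}\label{sec:spectrum}

\subsection{The spectral KLRW algebras}
Algebraic $K$-theory is a lax symmetric monoidal functor, and it takes semi-orthogonal decompositions to direct sums \cite{BGT}. Therefore
\[
\bR^\sigma_d(\bi,\bj):=K\bigl(\cH^\sigma_d(\bi,\bj)\bigr)
\]
defines a category $\bR$ enriched in graded $K(\Bbbk)$-modules, and \eqref{eq:concat} gives a concatenation functor $\bR\otimes\bR\to\bR$. By Theorem \ref{thm:exceptional}, the morphism spectra are free on the standard diagrams. By Theorem \ref{thm:klr}(1), we have $\bR\otimes_{K(\Bbbk)}\Z=\sR$. In particular we obtain lifts $\widetilde\bT$ and $\widetilde\bB$ of $\tT$ and $\tB$.

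We call base change from $K(\Bbbk)$ to $\pi_0$ \emph{reduction}. A map of bounded below modules is an equivalence if its reduction is. Likewise, a bounded below module is free if its reduction is a free abelian group in degree zero.

To pass from $\tT$ to $T$ we need to know that the quotient has no higher derived terms. Let $\cV$ be the localizing subcategory of the derived category of $\tT$ generated by the grading shifts of $\tP(\bi)$ for violating $\bi$. It contains $\tP(i)\circ M$ for every $M$, and it is closed under $-\circ M$. The exact sequence below is a version of one due to Kang and Kashiwara \cite{KK}.

\begin{lemma}\label{lem:quotient}
Work over $\Z$. Call a $T$-module a \emph{lattice} if it is free of finite rank over $\Z$.
\begin{enumerate}
\item Let $M$ be a lattice of weight $\nu$, meaning the sum of the red letters minus the black weight. There is a lattice $F_iM$ and an exact sequence
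\[
0\to q^{(\nu,\alpha_i)}\tP(i)\circ M\to M\circ\tP(i)\to F_iM\to0,
\]
compatible with the endomorphism of $\tP(i)$ given by the dot.
\item Each $Te(\bi)$ is a lattice, and the kernel of $\tP(\bi)\to Te(\bi)$ lies in $\cV$. In particular $T\Lot_{\tT}T=T$, so $\RHom$ and $\Lot$ of $T$-modules may be computed over $\tT$.
\item Each $Be(\bi)$ is a lattice, and $T\Lot_{\tT}\tB=B=\tB\Lot_{\tT}T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{eq:shuffle}, the part of $M\circ\tP(i)$ on violating words comes from one shuffle, which moves the new letter to the front. This part is isomorphic to $q^{(\nu,\alpha_i)}\tP(i)\boxtimes M$, compatibly with the dot. Indeed, the correction terms in the relations involve shorter shuffles, and these vanish on violating words. Induction gives the first map, and its cokernel is a finitely generated $T$-module. Over a field $\F$, the source and target are free $\F[x]$-modules of the same finite rank, where $x$ is the dot. The cokernel is finite-dimensional by Theorem \ref{thm:webster}(1). So the map is injective over every field. Hence it is injective over $\Z$, and its cokernel is a lattice.

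(2) Append the letters of $\bi$ one at a time. By (1), appending a black letter takes a lattice to a lattice modulo $\cV$. By \eqref{eq:shuffle}, appending a red letter takes a lattice to a lattice. Thus $\tP(\bi)$ surjects onto a lattice with kernel in $\cV$, and this lattice must be $Te(\bi)$.

(3) If both crossing red letters lie in $\bi_1$, respectively in $\bi_2$, the basis theorem gives
\begin{equation}\label{eq:local}
\tB e(\bi_1\bi_2)=\tB e(\bi_1)\circ\tP(\bi_2),\quad\text{respectively}\quad \tB e(\bi_1\bi_2)=\tP(\bi_1)\circ\tB e(\bi_2).
\end{equation}
So $\tB e(\bi)\in\cV$ for violating $\bi$. Suppose next that $\bi=\bi'\mu$, where $\mu$ is the second of the two crossing letters. By \eqref{eq:standard}, the functor $M\mapsto\tB\Lot_{\tT}(M\circ\tP(\mu))$ just inserts $\mu$ into the words supporting $M$. It is exact and preserves lattices, and we have seen that it preserves $\cV$. By (2), $\tB e(\bi)$ is a lattice modulo $\cV$. The same holds for general $\bi$, by \eqref{eq:local} and the argument in (2). Thus $T\Lot_{\tT}\tB e(\bi)$ is a lattice in degree zero, and it vanishes for violating $\bi$. This proves the first equality, and the second follows by reflection.
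\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:klr}(2)]
It remains to lift $T$. Let $\bT$ be the derived quotient of $\widetilde\bT$ by the violating words. If $e$ is the sum of their idempotents, its underlying bimodule is the cofiber of
\[
\widetilde\bT e\otimes_{e\widetilde\bT e}e\widetilde\bT\longrightarrow\widetilde\bT .
\]
So $\bT$ is connective, and its formation commutes with reduction. By Lemma \ref{lem:quotient}(2) its reduction is $T$. Hence $\bT$ is free over $K(\Bbbk)$.
\end{proof}

For $\bT$-modules $\bM,\bM'$ we put
\[
\bM\circ\bM'=\bT\otimes_{\widetilde\bT\otimes\widetilde\bT}(\bM\boxtimes\bM'),\qquad \bB=\bT\otimes_{\widetilde\bT}\widetilde\bB\otimes_{\widetilde\bT}\bT .
\]
By Lemma \ref{lem:quotient} these reduce to $M\circ M'$ and $B$. From now on $\fg$ is of finite type.

\begin{lemma}\label{lem:invertible}
The bimodule $\bB$ is invertible, and its inverse is bounded below.
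\end{lemma}

\begin{proof}
Fix a multiset of letters. Over every field, $B$ has finite projective dimension as a left module, by Theorem \ref{thm:webster}(5). Its syzygies over $\Z$ are lattices, and the locus in $\operatorname{Spec}\Z$ where a given syzygy is projective is open. Hence one of them is projective, and $B$ is perfect. So $\bB$ is perfect as a left module \cite[Section 2.7.3]{SAG}. Its dual is therefore bounded below and commutes with base change. The evaluation and coevaluation maps are equivalences over every field. By finite generation they are equivalences over $\Z$, and hence over $K(\Bbbk)$.
\end{proof}

\subsection{Rigid modules and the construction of $\X_\fg(L)$}
Fix a finite set of colors, and an integer $N$ such that all of them are $\F_p$-positive for $p\nmid N$. By Example \ref{ex:positive} this covers both statements of Theorem \ref{thm:links}, with $N=1$ in the first. We extend scalars to
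\[
\K=K(\Bbbk)[1/N],\qquad\Lambda=\pi_0\K=\Z[1/N].
\]
Below, $\F$ ranges over the residue fields $\F_p$ of $\Lambda$. Choose a graded $T$-stable lattice in the rational module $U_\lambda$, and denote it again by $U_\lambda$. Its base change to a field has the graded dimension and the support of the module in Theorem \ref{thm:webster}(4). A module with that support is determined by its restriction to the matrix algebra $R^\lambda_{\lambda+\lambda^*}$, so the two are isomorphic.

\begin{definition}
A bounded complex $X$ of finitely generated $T$-modules is \emph{rigid} if $\RHom(X_\F,X_\F)_0=\F$ for all $\F$. The subscript $0$ refers to the $q$-degree.
\end{definition}

\begin{lemma}\label{lem:rigid}
A rigid complex $X$ is the reduction of a bounded below $\bT$-module $\mathbf X$. Let $\mathbf Y$ be a bounded below $\bT$-module whose reduction $Y$ has finitely generated homology groups. If $Y_\F\simeq X_\F$ for all $\F$, then $\mathbf Y\simeq\mathbf X$.
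\end{lemma}

\begin{proof}
The complex $\RHom(Y,X)_0$ has finitely generated cohomology groups, and its base change to each $\F$ is $\F$. So it is $\Lambda$. A generator is an equivalence over each $\F$, and hence is an equivalence $Y\simeq X$. In the same way $\RHom(X,X)_0=\Lambda$. It follows that
\[
\Ext^s(X,X\Lot_\Lambda\pi_t\K)_0=0\qquad\text{for }s>0 .
\]
For $t\geq1$, the ring $\tau_{\le t}\K$ is a square-zero extension of $\tau_{\le t-1}\K$ by $\pi_t\K[t]$. The obstruction to lifting a module across this extension lies in the group above with $s=t+2$. The obstruction to lifting a map lies in the group with $s=t+1$; see \cite[Section 16.2]{SAG}. Both vanish. Passing to the limit over $t$ \cite[Section 19.2.1]{SAG} gives $\mathbf X$, and a map $\mathbf Y\to\mathbf X$ whose reduction is an equivalence.
\end{proof}

The following proposition is the only place where positivity is used.

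\begin{proposition}\label{prop:cup}
Let $\lambda$ be $\F$-positive. Over $\F$, the complex $\dot U_\lambda\Lot_TU_\lambda$ is concentrated in $q$-degrees $\geq0$, and its part in $q$-degree zero is $\F$.
\end{proposition}

\begin{proof}
Put $N_\beta=\dot U_\lambda\Lot_T\Delta_\beta$. By Theorem \ref{thm:webster}(3), our complex has a finite filtration with quotients $N_\beta\Lot_{A_\beta}\dot N_\beta$. The value of $N_\beta$ on a projective $A_\beta$-module $P\boxtimes P'$ is $\dot U_\lambda\Lot_{\tT}(P\circ P')$. We compute it for $P=Te(\lambda\bi)$ and $P'=Te(\lambda^*j_1\dots j_b)$.

By Lemma \ref{lem:quotient}(2), we may replace $P$ by $\tP(\lambda\bi)$. By Lemma \ref{lem:quotient}(1), $P'$ is an iterated cone of $2^b$ projective $\tT$-modules. Their words are obtained from $\lambda^*$ by attaching $j_1,\dots,j_b$ in turn, each on the left or on the right. The module $U_\lambda$ vanishes on words ending in a black letter, so only one term survives. The value is therefore
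\begin{equation}\label{eq:Nbeta}
e(\lambda\,\bi\,j_b\dots j_1\,\lambda^*)\,U_\lambda ,
\end{equation}
placed in homological degree $b$. With $\nu=\lambda^*-\beta$, its $q$-degree is raised by
\[
\sum_r(\lambda^*-\alpha_{j_1}-\dots-\alpha_{j_{r-1}},\alpha_{j_r})=\tfrac12\bigl((\lambda,\lambda)-(\nu,\nu)\bigr)+(\rho,\beta).
\]
In particular, $N_\beta$ is a module placed in a single homological degree.

Let $v_-\in V_\lambda$ be the class of the self-dual simple $R^\lambda_{\lambda+\lambda^*}$-module. It is a lowest weight vector of norm one. Let $\theta\colon V_{\lambda^*}\to V_\lambda$ be the linear isomorphism that sends $v_{\lambda^*}$ to $v_-$ and exchanges $E_i$ with $F_i$. It is an isometry. By Theorem \ref{thm:webster}(2), the graded dimension of \eqref{eq:Nbeta} is $\langle F_{j_1}\cdots F_{j_b}[P],v_-\rangle$. Move the $F_j$ to the other side and include the shift. We find that the value of $N_\beta$ on $P\boxtimes P'$ has graded dimension
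\[
q^{(\rho,\beta)}\,\langle[P],\theta[P']\rangle .
\]
By linearity this formula holds for all projectives $P,P'$.

Now let $P,P'$ be projective covers of self-dual simple modules. Expand $\theta[P']$ in the basis of Definition \ref{def:positive}, and let $a$ be the least order at $q=0$ of a coefficient. The Gram matrix is the identity at $q=0$, so the norm of $\theta[P']$ has order $2a$. This norm lies in $1+q\Z[q]$, so $a=0$. Hence $\langle[P],\theta[P']\rangle$ has no negative powers of $q$.

Thus, over the basic algebra of $A_\beta$, the module $N_\beta$ lies in $q$-degrees $\geq(\rho,\beta)$. That algebra is non-negatively graded, so $N_\beta\Lot_{A_\beta}\dot N_\beta$ lies in $q$-degrees $\geq2(\rho,\beta)$. This bound is positive for $\beta\neq0$. For $\beta=0$, both the basic algebra and the module are $\F$.
\end{proof}

A \emph{lower diagram} is a tangle diagram with empty source, composed of crossings, twists and rightmost cups. An \emph{upper diagram} is the reflection of a lower one. The functors $B^{\pm1}\Lot_T-$ and $-\circ U_\lambda$ are defined over $\Lambda$. So a lower diagram $t$ determines a bounded complex $M(t)$ of left $T$-modules, and an upper diagram determines a bounded complex of right $T$-modules.

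\begin{lemma}\label{lem:trivial}
The complex $M(t)$ is rigid.
\end{lemma}

\begin{proof}
By reflection we may assume that $t$ is a lower diagram. Work over $\F$. The diagram is isotopic to a row of cups followed by a braid, and braids act by equivalences. So it suffices to treat $C=U_{\lambda_1}\circ\dots\circ U_{\lambda_n}$. The words supporting each factor begin and end with red letters, so only trivial shuffles occur in \eqref{eq:shuffle}. Hence the restriction of $C$ along concatenation is $U_{\lambda_1}\boxtimes\dots\boxtimes U_{\lambda_n}$. By adjunction,
\[
\RHom(C,C)=\bigotimes_r\RHom(U_{\lambda_r},U_{\lambda_r}).
\]
Since $U_\lambda$ is self-dual, each factor is dual to the complex in Proposition \ref{prop:cup}. So each factor lies in $q$-degrees $\le0$, with $\F$ in degree zero.
\end{proof}

Let $\bM(t)$ be the lift of $M(t)$ given by Lemma \ref{lem:rigid}. By that lemma and Theorem \ref{thm:webster}(5), it depends only on the isotopy class of $t$.

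\begin{definition}\label{def:X}
Present $L$ as the composite of a lower diagram $t^-$ and an upper diagram $t^+$, for example as a plat closure. Define
\[
\X_\fg(L)=\X(t^+,t^-):=\bM(t^+)\otimes_{\bT}\bM(t^-).
\]
\end{definition}

Its base change to a field is $M(t^+)\Lot_TM(t^-)$, which is Webster's complex of the diagram. This proves Theorem \ref{thm:links}(2).

\subsection{Birman moves}

\begin{lemma}\label{lem:slide}
Let $g$ be a crossing, a twist or a rightmost cup. If $t^+g$ is isotopic to an upper diagram $s$, then $\X(t^+,gt^-)\simeq\X(s,t^-)$.
\end{lemma}

\begin{proof}
The bimodule of $g$ has a bounded below lift $\mathbf G$. For a crossing we take $\bB^{\pm1}$, using Lemma \ref{lem:invertible}. For a twist we take a shift of $\bT$. For a cup we take $\bT\circ\mathbf U_\lambda$, where $\mathbf U_\lambda$ lifts $U_\lambda$. Lemma \ref{lem:rigid} and Theorem \ref{thm:webster}(5) give
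\[
\mathbf G\otimes_\bT\bM(t^-)\simeq\bM(gt^-),\qquad\bM(t^+)\otimes_\bT\mathbf G\simeq\bM(s).
\]
So both sides are equivalent to $\bM(t^+)\otimes_\bT\mathbf G\otimes_\bT\bM(t^-)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:links}(1)]
Write $\cup_n$ and $\cap_n$ for rows of $n$ cups and caps. We omit the twists that record the framing. Lemma \ref{lem:slide} lets us move crossings freely between $t^+$ and $t^-$. So every presentation gives the same spectrum as some plat presentation $(\cap_n,b\,\cup_n)$, where $b$ is a braid on $2n$ strands.

By Birman's theorem \cite{Bi}, two plat presentations of a link are related by the following moves and their inverses. The moves can be chosen to follow a given isotopy, so they carry orientations and colors along.
\begin{itemize}
\item Replace $b$ by $hbh'$, where $\cap_nh$ is isotopic to $\cap_n$ and $h'\cup_n$ is isotopic to $\cup_n$.
\item Add two strands to $b$ on the right, and compose with the crossing $\sigma_{2n}$.
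\end{itemize}
For the first move,
\[
\X(\cap_n,hbh'\cup_n)\simeq\X(\cap_nh,bh'\cup_n)\simeq\X(\cap_n,b\,\cup_n).
\]
For the second move, the new lower diagram is isotopic to $\sigma_{2n}\,g\,b\,\cup_n$, where $g$ is a rightmost cup. The tangle $\cap_{n+1}\sigma_{2n}\,g$ is isotopic to $\cap_n$. Applying Lemma \ref{lem:slide} to $\sigma_{2n}$ and then to $g$ finishes the proof.
\end{proof}

\subsection{Split unions and Steenrod operations}

\begin{proof}[Proof of Theorem \ref{thm:links}(3)]
Take plat presentations $(\cap_n,t)$ of $L$ and $(\cap_{n'},t')$ of $L'$. By \eqref{eq:local} and Lemma \ref{lem:quotient}(3), a crossing within one factor of $M\circ M'$ acts on that factor. Hence $M(t\sqcup t')\simeq M(t)\circ M(t')$ over every $\F$. Lemma \ref{lem:rigid} gives $\bM(t\sqcup t')\simeq\bM(t)\circ\bM(t')$, and similarly for the caps.

Tensoring with an induced module is the same as restricting the other factor along concatenation. The natural map from $\bM(\cap_n)\boxtimes\bM(\cap_{n'})$ to the restriction of $\bM(\cap_n)\circ\bM(\cap_{n'})$ is an equivalence, because its reduction is one, as in Lemma \ref{lem:trivial}. Therefore
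\[
\X_\fg(L\sqcup L')\simeq\bigl(\bM(\cap_n)\boxtimes\bM(\cap_{n'})\bigr)\otimes_{\widetilde\bT\otimes\widetilde\bT}\bigl(\bM(t)\boxtimes\bM(t')\bigr).
\]
Since $\bT\otimes_{\widetilde\bT}\bT=\bT$, the right side is $\X_\fg(L)\otimes_\K\X_\fg(L')$.
\end{proof}

Write $H^*(L;\F_p)=\pi_{-*}\Hom_\K(\X_\fg(L),\F_p)$ for the dual of Webster's homology.

\begin{corollary}\label{cor:steenrod}
Let $\fg$ be simply-laced and $p\nmid N$.
\begin{enumerate}
\item For $p=2$, the subalgebra $\mathcal A(1)$ of the Steenrod algebra generated by $\Sq^1$ and $\Sq^2$ acts on $H^*(L;\F_2)$, with the Cartan formula for split unions. For odd $p$, the reduced power $P^1$ acts on $H^*(L;\F_p)$. These operations preserve the $q$-degree and are link invariants.
\item Let $N=1$. Suppose that in some $q$-degree the integral homology lies in three consecutive degrees. Then that summand of $\X_\fg(L)$ is $K(\Z)\wedge Y$ for a finite spectrum $Y$, which is unique up to equivalence.
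\end{enumerate}
\end{corollary}

\begin{proof}
(1) For $p=2$, extend scalars along the ring map $K(\Z)\to ko$. The graded ring of $ko$-linear endomorphisms of $\F_2$ is the Hopf algebra $\mathcal A(1)$. For odd $p$, choose a prime $l$ which generates $(\Z/p^2)^\times$. By \cite{Qu}, the unit map from the sphere $\mathbb S$ induces an equivalence $\tau_{\le2p-3}\mathbb S_{(p)}\simeq\tau_{\le2p-3}K(\F_l)_{(p)}$. Extend scalars to this ring. Through degree $2p-2$, its linear endomorphisms of $\F_p$ are the usual Steenrod operations.

(2) The unit $\mathbb S\to K(\Z)$ is an isomorphism on $\pi_0,\pi_1,\pi_2$. After a shift, the summand has finitely many cells, of dimensions $0,\dots,3$. Its attaching maps lie in homotopy groups of degree at most two, so they lift successively to $\mathbb S$. This constructs $Y$. If $Y'$ is another choice, we get a map $Y\to\tau_{\le2}\mathbb S\wedge Y'$. It lifts to $Y'$, because $Y$ has dimension at most three. The lift is a homology isomorphism.
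\end{proof}

\begin{example}\label{ex:nontrivial}
The spectrum $\X_\fg(L)$ is not in general the smash product of $K(\Z)$ with a wedge of Moore spectra. Let $\fg=\mathfrak{sl}_2$, and let $O$ be the unknot colored by the adjoint representation. Its integral complex is $\dot U_\lambda\Lot_TU_\lambda$. The filtration in Theorem \ref{thm:webster}(3) is valid over $\Z$, since the maps from $\Delta_\beta\otimes_{A_\beta}\dot\Delta_\beta$ onto its quotients have torsion-free source and are rational isomorphisms. Of the three resulting pieces, the outer two have rank one. For the middle one, $A_\beta=\Z[x,y]/(x^2,y^2)$, and \eqref{eq:Nbeta} gives $N_\beta=A_\beta/(x+y)$ up to shifts. So this piece is the Hochschild complex of $\Z[x]/(x^2)$, whose homology has a summand $\Z/2$ in every odd degree.

Hence $\Sq^1a\neq0$ for some $a\in H^*(O;\F_2)$. If $\Sq^2a=0$, then
\[
\Sq^2(a\otimes a)=\Sq^1a\otimes\Sq^1a\neq0 .
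\]
So $\Sq^2$ is nonzero for $O$ or for $O\sqcup O$, whereas it vanishes for wedges of Moore spectra.
\end{example}

\subsection{Relation to the Khovanov homotopy type}\label{sec:relation}
For the vector representation of $\mathfrak{sl}_2$, Webster's homology is Khovanov homology up to regrading \cite{W3}. There are then two lifts to $K(\Z)$: the spectrum $\X_{\mathfrak{sl}_2}(L)$, and the smash product of $K(\Z)$ with the spectrum of \cite{LS,KW}. We have not determined whether they agree, up to the usual regrading and mirror conventions. We also have not constructed maps for link cobordisms.

Two further restrictions remain. In types $B,C,F,G$ the ring $K(\F_p)$ agrees with $\Z$ after localization at $p$, so the refinement carries no new information at that one prime. In every type, descending from $K(\Bbbk)$ to the sphere is left open. Section \ref{sec:spectrum} uses only that $\bR$ is a free lift of $\sR$ with a concatenation functor. So any such lift over the sphere would give stable homotopy types for the same colors, by the same proof.

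\end{document}
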